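# The Kneser–Poulsen conjecture in rank $d+5$, on the 2-sphere, and in the hyperbolic plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arman, Bondarenko, Prymak and Radchenko proved the Kneser–Poulsen inequalities for at most $d+5$ balls in $\mathbb R^d$. We replace the number $N$ of balls by the rank of an explicit $N\times(2d+3)$ matrix, and we prove the resulting theorem in both $\mathbb R^d$ and $\mathbb S^d$. For $d=2$ the rank condition always holds, which settles the conjecture on $\mathbb S^2$. A companion identity settles it in $\mathbb H^2$. In Euclidean space we obtain new cases with arbitrarily many balls. They include all contractions of congruent balls in $\mathbb R^3$ whose centers lie on a sphere, and all contractions in $\mathbb R^d$ that move at most four balls.

## 1. Introduction

Let $\mathbb X$ be $\mathbb R^d$, $\mathbb S^d$ or $\mathbb H^d$, with $d\ge2$. A configuration $Q=(q_1,\dots,q_N)$ is a *contraction* of $P=(p_1,\dots,p_N)$ if $\operatorname{dist}(q_i,q_j)\le\operatorname{dist}(p_i,p_j)$ for all $i,j$. Fix radii $r_i>0$, with $r_i<\pi$ on the sphere. The Kneser–Poulsen conjecture asserts that the closed balls then satisfy
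$$
\operatorname{vol}\bigcup_i B(q_i,r_i)\le\operatorname{vol}\bigcup_i B(p_i,r_i),\qquad
\operatorname{vol}\bigcap_i B(q_i,r_i)\ge\operatorname{vol}\bigcap_i B(p_i,r_i).\tag{KP}
$$

### Previous results

In $\mathbb R^d$, Csikós [Cs98] proved (KP) for continuous contractions. Bezdek and Connelly [BC02] proved it whenever there is a piecewise analytic contracting motion in $\mathbb R^{d+2}$. This covers $d=2$, the case $N\le d+3$, and the case where the vectors $q_i-p_i$ span at most two dimensions. Wu and Peng [WP] reached $N\le d+4$.

The best known bound is $N\le d+5$, due to Arman, Bondarenko, Prymak and Radchenko [ABPR, Theorem 1.1]. They also proved (KP) for contractions that factor through a family of spheres with a common point [ABPR, Theorem 1.3]. Gorbovickis [Go14] proved the union inequality when the intersection of any two contracted balls meets at most $d+1$ of the others.

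In $\mathbb S^d$ and $\mathbb H^d$, (KP) is known for continuous contractions [Cs01]. In $\mathbb S^d$ it is also known for hemispheres [BC04]. For arbitrary contractions and radii it has remained open even for $d=2$; see the survey [BLN]. Gorbovickis [Go18] proved the union inequality in $\mathbb S^2$ and $\mathbb H^2$ when the initial union has simply connected interior, and the intersection inequality in $\mathbb S^2$ when the initial intersection is connected. Csikós and Horváth [CH] proved the intersection inequality in $\mathbb H^2$.

### New results

A real function $\Phi$ on the subsets of $[N]=\{1,\dots,N\}$ is *supermodular* if
$$
\Phi_{ij}(S):=\Phi(S\cup\{i,j\})-\Phi(S\cup\{i\})-\Phi(S\cup\{j\})+\Phi(S)\ge0
$$
for all $S$ and all distinct $i,j\notin S$. We always assume $\Phi(\emptyset)=0$. We study the inequality
$$
\int_{\mathbb X}\Phi(\{i:x\in B(p_i,r_i)\})\,dx\le\int_{\mathbb X}\Phi(\{i:x\in B(q_i,r_i)\})\,dx.\tag{1}
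$$
The two inequalities (KP) are the cases $\Phi_\cup(S)=-\mathbf 1_{\{S\ne\emptyset\}}$ and $\Phi_\cap(S)=\mathbf 1_{\{S=[N]\}}$.

Define $\operatorname{rk}(P,Q,r)$ to be the rank of the $N\times(2d+3)$ matrix whose $i$th row is
$$
\begin{aligned}
&\big(1,\ p_i,\ q_i,\ |p_i|^2-r_i^2,\ |q_i|^2-r_i^2\big)&&\text{in }\mathbb R^d,\\
&\big(p_i,\ q_i,\ \cos r_i\big)&&\text{in }\mathbb S^d\subset\mathbb R^{d+1}.
\end{aligned}
$$

**Theorem 1.** *Let $Q$ be a contraction of $P$ in $\mathbb R^d$ or $\mathbb S^d$, with $N$ arbitrary. If $\operatorname{rk}(P,Q,r)\le d+5$, then (1) holds for every supermodular $\Phi$. In particular, (KP) holds.*

The rank is at most $\min(N,2d+3)$. So Theorem 1 contains both the $d+5$ theorem of [ABPR] and the planar theorem of [BC02], and it extends both to the sphere.

**Theorem 2.** *The Kneser–Poulsen conjecture holds in $\mathbb S^2$ and in $\mathbb H^2$, for any number of disks and any radii. More generally, (1) holds there for every contraction and every supermodular $\Phi$.*

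**Theorem 3.** *Let $Q$ be a contraction of $P$ in $\mathbb R^d$ or $\mathbb S^d$, with $N$ arbitrary.*

1. *If $q_i=p_i$ for all but at most four indices, then (1) holds for every supermodular $\Phi$.*
2. *Suppose that for each pair $i,j$ whose distance strictly decreases, $B(q_i,r_i)\cap B(q_j,r_j)$ meets at most $d+3$ of the other balls $B(q_l,r_l)$. Then the union inequality holds.*

For comparison, the displacement criterion of [BC02] allows two moved balls, and [Go14] allows $d+1$ other balls.

A *radical center* of Euclidean balls $B(p_i,r_i)$ is a point $o$ whose power $|o-p_i|^2-r_i^2$ is independent of $i$. Congruent balls have one exactly when their centers lie on a sphere.

**Corollary 4.** *Let $Q$ be a contraction of $P$ in $\mathbb R^d$. Then (KP) holds, for any number of balls, in each of the following cases.*

1. *$d=3$, and at least one of the two families of balls has a radical center.*
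2. *$d=3$, the radii are arbitrary, and each of $P$ and $Q$ lies on a sphere.*
3. *$d=4$, and both families have radical centers.*

*Proof.* A radical center puts the corresponding one of the last two columns in the span of the first $2d+1$ columns. In case 2, the difference of the last two columns lies in that span. The rank is therefore at most $8$ in cases 1 and 2, and at most $9$ in case 3. ∎

A radical center of nonpositive power is already covered by [ABPR, Theorem 1.3]. Here the power is unrestricted.

**Example.** Let $u_1,\dots,u_4$ be unit vectors forming a regular tetrahedron, and let $s>0$. Let $P$ consist of these four points and the twelve points $u_j-su_i$ with $i\ne j$. Obtain $Q$ by replacing $s$ with $-s$. This "simplex with flaps" is the standard contraction in $\mathbb R^3$ with no continuous realization in $\mathbb R^5$ [CTZ]. The vectors $(|p_i|^2-1)_i$ and $(|q_i|^2-1)_i$ are both multiples of the indicator of the twelve flap points. For sixteen congruent balls the rank is thus at most $8$, and Theorem 1 applies.

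We do not settle $d+6$ balls in general position for $d\ge3$. The final remark explains where the method stops.

### Method

We write the difference of the two sides of (1) as a fixed distribution $K$ applied to nonnegative mixed second derivatives. This combines Slepian's interpolation [Sl] with the idea behind Ásgeirsson's mean value theorem (see [Hö]). For $d=2$, the distribution $K$ is a positive measure. For larger $d$ it is signed, but it is nonnegative on mollified homogeneous measures in dimension at most $d+5$. The rank hypothesis provides this homogeneity, whatever the number of balls.

Differentiation in the squared radius comes from [BC02, Go14, WP]. The main case of Lemma 6 is the planar convexity argument of [ABPR, Appendix A]. We isolate the hypothesis it needs and reproduce the proof in full.

## 2. A mean value identity

Fix $n\ge3$; later $n=d+1$. Write $d\theta$ for surface measure on $\mathbb S^{n-1}$. Let $W$ be a finite-dimensional real vector space and let $A_0,A_1:\mathbb R^n\to W$ be linear. Define a differential operator on $W$ by
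$$
L=\sum_{k=1}^n\big(\partial_{A_1e_k}^2-\partial_{A_0e_k}^2\big).
$$

A *lift* is a continuous family of linear maps $Z_t:\mathbb R^{n+2m}\to W$, for $0\le t\le1$ and some integer $m\ge0$, such that
$$
Z_tZ_t^{\mathsf T}=(1-t)A_0A_0^{\mathsf T}+tA_1A_1^{\mathsf T}.
$$
One lift, with $m=n$, is
$$
Z_t(x,y,y')=\sqrt{1-t}\,A_0x+\sqrt t\,A_1y\qquad(x,y,y'\in\mathbb R^n).\tag{2}
$$
For $w\in C^\infty(W)$ put
$$
J_w(s)=\int_0^1\int_{|z|^2<s}w(Z_tz)\,dz\,dt,\qquad K(w)=\pi^{-m}J_w^{(m)}(1).
$$
The substitution $z=\sqrt s\,z'$ shows that $J_w$ is smooth for $s>0$. It also shows that $K$ is a distribution supported in the compact set
$$
E=\{Z_tz:\ |z|\le1,\ 0\le t\le1\}.
$$

**Lemma 5.** *The distribution $K$ does not depend on the lift, and $K(w)$ is continuous in $(A_0,A_1)$. For every $u\in C^\infty(W)$,*
$$
\int u(A_1\theta)\,d\theta-\int u(A_0\theta)\,d\theta=\tfrac12K(Lu).\tag{3}
$$
*If $n=3$, then $K$ is the positive measure*
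$$
K(w)=\frac1{2\pi}\int_0^1\tau(1-\tau)\iint w\big((1-\tau)A_0\theta+\tau A_1\theta'\big)\,d\theta\,d\theta'\,d\tau.\tag{4}
$$

*Proof.* For $v\in\mathbb R^n$ write
$$
\sigma(|v|^2)=\int e^{\langle v,\theta\rangle}d\theta,\qquad
\psi(|v|^2)=\int_{|x|<1}e^{\langle v,x\rangle}dx.
$$
Differentiating in $v$ and applying the divergence theorem gives $\sigma'=\psi/2$.

Let $\xi\in W^*$, and put $a=|A_0^{\mathsf T}\xi|$ and $b=|A_1^{\mathsf T}\xi|$. To compute $K(e^\xi)$, rotate $Z_t^{\mathsf T}\xi$ into $\mathbb R^n\times\{0\}$ and integrate out the last $2m$ coordinates. This produces the weight $\pi^m(s-|x|^2)^m/m!$ on the ball $|x|^2<s$ in $\mathbb R^n$. After $m$ differentiations we obtain
$$
K(e^\xi)=\int_0^1\psi\big((1-t)a^2+tb^2\big)\,dt=2\,\frac{\sigma(b^2)-\sigma(a^2)}{b^2-a^2},\tag{5}
$$
where the quotient is understood as a limit if $a=b$.

A compactly supported distribution is determined by its values on exponentials. Hence $K$ is independent of the lift, and its continuity follows by using the lift (2). Since $Le^\xi=(b^2-a^2)e^\xi$, formula (5) also proves (3).

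For $n=3$ we have $\sigma(a^2)=4\pi\sinh(a)/a$. Integration by parts gives
$$
\frac{\sinh b}b-\frac{\sinh a}a=(b^2-a^2)\int_0^1\frac{\sinh((1-\tau)a)}a\,\frac{\sinh(\tau b)}b\,d\tau.
$$
Together with (5), this proves (4) for exponentials, and hence for all $w$. ∎

## 3. A planar convexity lemma

Let $\Sigma=(0,1)\times\mathbb R$ have coordinates $(t,\rho)$, and put $\gamma=t(1-t)$. For functions on $\Sigma$, primes denote derivatives along an affinely parametrized line.

**Lemma 6.** *Let $F\in C^\infty(\Sigma)$ have positive definite Hessian and compact sublevel sets. Let $h\in C^2(\Sigma)$ be nonnegative. Assume one of the following:*

* *(i) along every line, $(\gamma F)''''\le0$ and $hh''\ge\frac34(h')^2$;*
* *(ii) $\gamma F$ is a polynomial of degree at most two, and $h$ is convex.*

*Then $H(s)=\int_{\{F<s\}}h\,\gamma^{-2}\,dt\,d\rho$ is convex on $\mathbb R$.*

*Proof.* The function $H$ is continuous and nondecreasing. It vanishes for $s\le\min F$ and is $C^2$ for $s>\min F$. It therefore suffices to fix $s>\min F$ and show that $H''(s)\ge0$. Put $\Omega=\{F<s\}$ and $G=\gamma\,(s-F)$.

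*Step 1: removing the weight $\gamma^{-2}$.* For small $|\varepsilon|$, let $I(\varepsilon)$ be the integral of $h$ over the domain bounded by the level curve $G=-\varepsilon$ near $\partial\Omega$. We claim that $H''(s)=I''(0)$.

Near $\partial\Omega$, use a partition of unity and local coordinates $(r,y)$ with $r=G$. Let $a(r,y)$ be the localized density of $h\gamma^{-2}\,dt\,d\rho$. The set $\{F<s+\varepsilon\}$ is $\{r>r_\varepsilon\}$, where $r_\varepsilon+\varepsilon\gamma(r_\varepsilon,y)=0$. At $\varepsilon=0$, the first two derivatives of $r_\varepsilon$ are $-\gamma$ and $2\gamma\,\partial_r\gamma$. Thus, at $\varepsilon=0$,
$$
\frac{d^2}{d\varepsilon^2}\int_{r>r_\varepsilon}a\,dr=-\partial_r(a\gamma^2)\big|_{r=0}=\frac{d^2}{d\varepsilon^2}\int_{r>-\varepsilon}a\gamma^2\,dr.
$$
This proves the claim.

*Step 2: reduction to a chord.* On $\Omega$, the function $\log G=\log\gamma+\log(s-F)$ has negative definite Hessian. So $G$ has a unique critical point in $\Omega$, a nondegenerate maximum with value $G_0>0$. On a line through this point, let $x$ be the signed distance from it. Write
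$$
G(x)=G_0-x^2g(x),\qquad G'(x)=-x\,v(x).
$$
Then $v=2g+xg'$, and Taylor's formula gives
$$
g(x)=-\int_0^1(1-\tau)G''(\tau x)\,d\tau,\qquad v(x)=-\int_0^1G''(\tau x)\,d\tau.\tag{6}
$$
Both $g$ and $v$ are positive on the closed chord cut out by $\overline\Omega$. In its interior this follows from the negative definite Hessian of $\log G$. At its ends it follows from $G=0$ and the positivity of the outward derivative of $F$.

Let $x_-<0<x_+$ be the roots of $G=-\varepsilon$ near the ends of the chord. They depend smoothly on $\varepsilon$ and on the line, and $dx_\pm/d\varepsilon=1/(x_\pm v(x_\pm))$. In polar coordinates, $I(\varepsilon)$ is the integral over these lines of $\int_{x_-}^{x_+}|x|h\,dx$. The first $\varepsilon$-derivative of this chord integral is $(h/v)(x_+)+(h/v)(x_-)$. At $\varepsilon=0$ we have $x_\pm=\pm\sqrt{G_0/g(x_\pm)}$, so the second derivative is
$$
\frac{\Lambda(x_+)-\Lambda(x_-)}{\sqrt{G_0}},\qquad \Lambda=\frac{\sqrt g}{v}\Big(\frac hv\Big)'.
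$$
It remains to show that $\Lambda'\ge0$ on the chord.

*Step 3: monotonicity of $\Lambda$.* In case (ii), $g$ and $v$ are constant, so $\Lambda'$ is a positive multiple of $h''\ge0$.

In case (i) we have $G''''\ge0$, so (6) gives $v''\le g''\le0$. Put
$$
\kappa=\frac{g'}g,\qquad\lambda=\frac{v'}v,\qquad U=-\frac{g''}g,\qquad T=-\frac{v''}v,\qquad\beta=x\kappa.
$$
Direct differentiation gives
$$
\Lambda'=\frac{\sqrt g}{v^2}\Big[h''+\big(\tfrac\kappa2-3\lambda\big)h'+\big(3\lambda^2-\tfrac{\kappa\lambda}2+T\big)h\Big].
$$
Where $h=0$, we have $h'=0$ and $h''\ge0$, so the bracket is nonnegative. Where $h>0$, the hypothesis on $h$ bounds the bracket below by $h$ times a quadratic polynomial in $h'/h$. This polynomial has leading coefficient $3/4$ and discriminant $-(3T+\frac32\kappa\lambda-\frac14\kappa^2)$.

Concavity of $g$ gives $g-xg'\ge g(0)>0$, so $\beta<1$. Moreover,
$$
2+\beta=\frac vg>0,\qquad\lambda=\frac{3\kappa-xU}{2+\beta},\qquad T\ge\frac U{2+\beta}\ge0.
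$$
Hence
$$
(2+\beta)\big(3T+\tfrac32\kappa\lambda-\tfrac14\kappa^2\big)\ge\big(3-\tfrac32\beta\big)U+\big(4-\tfrac14\beta\big)\kappa^2\ge0.
$$
The discriminant is nonpositive, and therefore $\Lambda'\ge0$. ∎

When checking the Hessian condition, we will use the following identity for affine functions $Y$ and $l>0$:
$$
(Y^2/l)''=2(Y'l-Yl')^2/l^3.\tag{7}
$$

## 4. Positivity on homogeneous measures

A Radon measure $\mu$ on $W$ is *homogeneous of degree $-2$* if $\mu(sS)=s^{\dim W-2}\mu(S)$ for all Borel sets $S$ and all $s>0$.

**Proposition 7.** *Let $\dim W\le n+4$. Let $\mu\ge0$ be homogeneous of degree $-2$, and let $\eta\in C_c^\infty(W)$ be nonnegative. Then $K(\eta*\mu)\ge0$ for all $A_0,A_1$.*

*Proof.* For $n=3$ this follows from (4), so let $n\ge4$.

We may assume $\dim W=n+4$. Otherwise, add coordinates in which $A_0$ and $A_1$ vanish, and tensor $\mu$ with Lebesgue measure and $\eta$ with a smooth compactly supported probability density. Since $n+4\le2n$, the continuity in Lemma 5 lets us also assume that $A_0,A_1$ are injective and that their images span $W$.

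Choose coordinates $X_1,\dots,X_{n+4}$ on $W$ in which
$$
A_0A_0^{\mathsf T}=\operatorname{diag}(\alpha_j),\qquad A_1A_1^{\mathsf T}=\operatorname{diag}(1-\alpha_j).
$$
Both matrices have rank $n$. So, after reordering, $\alpha_1=\dots=\alpha_4=0$, $\alpha_5=\dots=\alpha_8=1$, and the remaining $n-4$ numbers lie in $(0,1)$. Put $l_j(t)=(1-t)\alpha_j+t(1-\alpha_j)$. Then $Z_t=\operatorname{diag}\big(\sqrt{l_j(t)}\big)$ is a lift with $m=2$. It suffices to prove that $J_{\eta*\mu}$ is convex.

By homogeneity, $\mu$ has the polar form $\rho^{n+1}d\rho\,d\nu(\omega)$, where $\nu$ is a finite positive measure on the unit sphere. Tonelli's theorem gives
$$
J_{\eta*\mu}(s)=\iint\eta(Y)\,H_{Y,\omega}(s)\,dY\,d\nu(\omega).
$$
Here $H_{Y,\omega}$ is the function $H$ of Lemma 6 for
$$
F(t,\rho)=\sum_{j=1}^{n+4}\frac{X_j^2}{l_j(t)},\qquad X=Y+\rho\omega,\qquad h(t,\rho)=\rho_+^{n+1}\prod_{j>8}l_j(t)^{-1/2}.
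$$
Fix $\omega$. For almost every $Y$, the line $Y+\mathbb R\omega$ has distance at least some $\delta>0$ from both subspaces $\{X_1=\dots=X_4=0\}$ and $\{X_5=\dots=X_8=0\}$. We check the hypotheses of Lemma 6(i) for such $Y$.

*Sublevel sets.* They are compact because $F\ge|Y+\rho\omega|^2$ and $F\ge\delta^2/\gamma$.

*Hessian.* By (7), each summand of $F$ is convex. Along a line with $t'=0$ we have $F''>0$, since $\omega\ne0$. Along a line with $t'\ne0$, the equality $F''=0$ at some point would give $X_j't=X_jt'$ there for $j\le4$. Then $X_1,\dots,X_4$ would all vanish where this line meets $t=0$, which is excluded.

*Fourth derivative.* If $l_j$ is constant along a line, then $\gamma X_j^2/l_j$ is a polynomial of degree at most four on it, with quartic coefficient $-(t'X_j')^2/l_j\le0$. Otherwise, polynomial division writes $\gamma X_j^2/l_j$ as a polynomial of degree at most three plus $R_j/l_j$. The constant $R_j$ is the value of $\gamma X_j^2$ at the zero of $l_j$. That zero has $t\notin(0,1)$, so $R_j\le0$. In both cases the fourth derivative is nonpositive in $\Sigma$.

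*Weight.* Where $\rho>0$, put $a=\rho'/\rho$, $b_j=l_j'/l_j$ and $k=h'/h$. With sums over $j>8$,
$$
k=(n+1)a-\tfrac12\sum b_j,\qquad \frac{h''}h=k^2-(n+1)a^2+\tfrac12\sum b_j^2.
$$
By the Cauchy–Schwarz inequality,
$$
(n+1)^2a^2=\Big(k+\tfrac12\sum b_j\Big)^2\le\Big(4+\frac{n-4}2\Big)\Big(\frac{k^2}4+\tfrac12\sum b_j^2\Big).
$$
Since $4+(n-4)/2\le n+1$, it follows that $h''/h\ge\frac34k^2$. Where $\rho\le0$, the function $h$ and its first two derivatives vanish.

By Lemma 6, $H_{Y,\omega}$ is convex for almost every $(Y,\omega)$. Hence $J_{\eta*\mu}$ is convex. ∎

## 5. Spherical caps

Let $a_i,b_i\in\mathbb R^n\setminus\{0\}$ for $i\in[N]$, and let $c\in\mathbb R^N$. Assume that
$$
\Delta_{ij}:=\langle b_i,b_j\rangle-\langle a_i,a_j\rangle\ge0,\qquad\Delta_{ii}=0.\tag{8}
$$
Let $A_0$ and $A_1$ be the $N\times n$ matrices with rows $a_i$ and $b_i$, respectively. Define caps in $\mathbb S^{n-1}$ by
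$$
C_i=\{\theta:c_i+\langle a_i,\theta\rangle\ge0\},\qquad C_i'=\{\theta:c_i+\langle b_i,\theta\rangle\ge0\}.
$$

**Proposition 8.** *Let $\Phi$ be supermodular. The inequality*
$$
\int\Phi(\{i:\theta\in C_i\})\,d\theta\le\int\Phi(\{i:\theta\in C_i'\})\,d\theta\tag{9}
$$
*holds in each of the following cases:*

* *(a) the matrix $(A_0\,|\,A_1\,|\,c)$ has rank at most $n+4$;*
* *(b) $a_i=b_i$ for all but at most four indices;*
* *(c) $\Phi=\Phi_\cup$, and whenever $\Delta_{ij}>0$, the set $C_i'\cap C_j'$ meets at most $n+2$ other caps $C_l'$.*

*Proof.* On $\mathbb R^N$ we have $L=\sum_{i\ne j}\Delta_{ij}\partial_i\partial_j$. Put $u(X)=\Phi(\{i:X_i>0\})$. The two sides of (9) are the integrals of $u(c+A_0\theta)$ and $u(c+A_1\theta)$.

Let $f=f_\varepsilon$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[\varepsilon,\infty)$. Define
$$
u_\varepsilon(X)=\sum_{S\subset[N]}\Phi(S)\prod_{l\in S}f(X_l)\prod_{l\notin S}(1-f(X_l)).\tag{10}
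$$
Then $u_\varepsilon\to u$ pointwise and boundedly as $\varepsilon\downarrow0$. For $i\ne j$,
$$
\partial_i\partial_ju_\varepsilon=f'(X_i)f'(X_j)\sum_{S\subset[N]\setminus\{i,j\}}\Phi_{ij}(S)\prod_{l\in S}f(X_l)\prod_{l\notin S\cup\{i,j\}}(1-f(X_l))\ \ge0.\tag{11}
$$

**Case (a).** Let $W\subset\mathbb R^N$ be the column space of $(A_0\,|\,A_1\,|\,c)$. The operator $L$ differentiates only in directions lying in $W$. So $L(u_\varepsilon|_W)\ge0$ by (8) and (11).

In the limit, $\mu=L(u|_W)$ is a nonnegative distribution on $W$, hence a Radon measure. Since $u(sX)=u(X)$ for $s>0$, this measure is homogeneous of degree $-2$.

Let $\eta\ge0$ be a mollifier on $W$ and put $\tilde u=\eta*(u|_W)$. By (3) and Proposition 7,
$$
\int\tilde u(c+A_1\theta)\,d\theta-\int\tilde u(c+A_0\theta)\,d\theta=\tfrac12K\big(\eta(c+\cdot)*\mu\big)\ge0.
$$
For almost every $\theta$, no coordinate of $c+A_0\theta$ or $c+A_1\theta$ vanishes, so $u$ is constant near each of these points. Shrinking the support of $\eta$ gives (9).

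If $n=3$, the matrix has seven columns and (a) always applies. For the other two cases we may thus assume $n\ge4$. Take $W=\mathbb R^N$ and $w=(\partial_i\partial_ju_\varepsilon)(c+\cdot)$. By (3), it suffices to show that $K(w)\ge0$ whenever $\Delta_{ij}>0$. We will use the identities
$$
f'=f'*\delta_0,\qquad f=f'*\mathbf 1_{(0,\infty)},\qquad1-f=f'*\mathbf 1_{(-\infty,0)}.\tag{12}
$$

**Case (b).** If $A_1-A_0$ has rank at most three, case (a) applies. Otherwise relabel and rotate so that $a_l=b_l$ for $l>4$ and the vectors $b_l-a_l$, $l\le4$, form a basis of $\mathbb R^4\times\{0\}$. Since $\Delta_{ij}>0$, at least one of $i,j$ is at most four.

Write $\bar x\in\mathbb R^4$ for the first four coordinates of $x\in\mathbb R^n$. Put $M=(A_0+A_1)/2$, and define $D:\mathbb R^4\to\mathbb R^N$ by $D\bar x=(A_1-A_0)x/2$. With $\tau=2t-1$, so that $1-\tau^2=4\gamma$, the maps
$$
Z_t(x,y)=Mx+D\big(\tau\bar x+\sqrt{1-\tau^2}\,y\big),\qquad(x,y)\in\mathbb R^n\times\mathbb R^4,
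$$
form a lift with $m=2$. Substituting $z=\tau\bar x+\sqrt{1-\tau^2}\,y$ gives
$$
J_w(s)=\frac1{16}\int_{\mathbb R^n}\int_0^1\int_{\mathbb R^4}w(Mx+Dz)\,\gamma^{-2}\,\mathbf 1\Big\{|x|^2+\frac{|z-\tau\bar x|^2}{4\gamma}<s\Big\}\,dz\,dt\,dx.
$$

Fix $x$. The first four coordinates of $c+Mx+Dz$ are affine coordinates for $z$, and the others are constant. By (11) and (12), the function $z\mapsto w(Mx+Dz)$ is a nonnegative combination of convolutions $\eta*\mu$. In each, $\eta\ge0$ is smooth and $\mu$ is Lebesgue measure on a cone of dimension two or three.

Polar coordinates on these cones express $J_w$ as a positive superposition of functions $H$ as in Lemma 6, with
$$
h=\rho_+\ \text{ or }\ \rho_+^2,\qquad F=|x|^2+\frac{|Y|^2}{4t}+\frac{|Y|^2}{4(1-t)},\qquad Y=z_0+\rho\omega-\tau\bar x.
$$
Here $|\omega|=1$, and $z_0$ is integrated against $\eta$.

For almost every $z_0$ we have $z_0\notin\operatorname{span}(\omega,\bar x)$. Then $|Y|$ is bounded away from zero, and $F$ has compact sublevel sets. By (7), $F''=0$ would force $Y't=Yt'$ and $Y'(1-t)=-Yt'$. These equations give $Y'=0$, then $t'=0$, and then $\rho'=0$. So the Hessian of $F$ is positive definite.

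Finally, $\gamma F=\gamma|x|^2+|Y|^2/4$ is quadratic. Approximate $h$ locally uniformly by smooth nonnegative convex functions of $\rho$. Lemma 6(ii) then shows that $H$ is convex. Hence $K(w)=\pi^{-2}J_w''(1)\ge0$.

**Case (c).** Let $S$ consist of $i$, $j$ and all $l$ for which $C_i'\cap C_j'\cap C_l'\ne\emptyset$. Then $|S|\le n+4$.

We claim that if $X\in c+E$ and $X_i,X_j,X_l\ge0$, then $l\in S$. Write $X=c+Z_tz$ with $|z|\le1$. For every nonnegative vector $\xi$ supported on $\{i,j,l\}$, condition (8) gives $|Z_t^{\mathsf T}\xi|\le|A_1^{\mathsf T}\xi|$. Therefore
$$
0\le\langle\xi,X\rangle\le\langle\xi,c\rangle+|A_1^{\mathsf T}\xi|=\max_{|y|\le1}\langle\xi,c+A_1y\rangle.
$$
By the minimax theorem, some $y$ in the unit ball satisfies $c_k+\langle b_k,y\rangle\ge0$ for $k=i,j,l$. Since $n\ge4$, we can move $y$ to the unit sphere in a direction orthogonal to $b_i,b_j,b_l$. This proves the claim.

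For $\Phi_\cup$, formula (11) reads
$$
\partial_i\partial_ju_\varepsilon=f'(X_i)f'(X_j)\prod_{l\ne i,j}(1-f(X_l)).
$$
By the claim, near each point of $c+E$ either $f'(X_i)f'(X_j)$ vanishes identically or all factors with $l\notin S$ equal $1$. Deleting those factors therefore does not change $K(w)$.

The remaining function depends only on the coordinates in $S$. So $K$ may be replaced by the corresponding distribution on $\mathbb R^S$, defined by the rows indexed by $S$. By (12), the function has the form $\eta*\mu$, where $\eta\ge0$ and $\mu$ is Lebesgue measure on an orthant of codimension two. Proposition 7 gives $K(w)\ge0$. ∎

**Proof of Theorems 1, 2 and 3 on the sphere.** Apply Proposition 8 with $n=d+1$, $a_i=p_i$, $b_i=q_i$ and $c_i=-\cos r_i$. For $d=2$, the rank is at most $7=d+5$. ∎

## 6. Euclidean space

We approximate a Euclidean contraction by spherical ones without increasing the rank.

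**Proof of Theorems 1 and 3 in $\mathbb R^d$.** Put
$$
\delta_i=\frac{|p_i|^2-|q_i|^2}4,\qquad m_i=\frac{2r_i^2-|p_i|^2-|q_i|^2}4.
$$
For large $R$, let $n=d+1$ and define
$$
a_i=(Rp_i,\ R^2-\delta_i),\qquad b_i=(Rq_i,\ R^2+\delta_i),\qquad c_i=m_i-R^2.
$$
Then
$$
\langle b_i,b_j\rangle-\langle a_i,a_j\rangle=\frac{R^2}2\big(|p_i-p_j|^2-|q_i-q_j|^2\big),
$$
so (8) holds exactly.

Let $e$ be the north pole. If $\theta\in C_i$, then
$$
\tfrac12R^2|\theta-e|^2=R^2(1-\theta_n)\le R\,|p_i|\,|\theta-e|+|m_i|+|\delta_i|.
$$
Thus $R|\theta-e|$ is bounded independently of $R$. The same holds on $C_i'$.

Use the chart $\theta=\big(x/R,\sqrt{1-|x|^2/R^2}\big)$. As $R\to\infty$, locally uniformly in $x$,
$$
c_i+\langle a_i,\theta\rangle\to\tfrac12\big(r_i^2-|x-p_i|^2\big),\qquad
c_i+\langle b_i,\theta\rangle\to\tfrac12\big(r_i^2-|x-q_i|^2\big).\tag{13}
$$
Also $R^d\,d\theta=(1+o(1))\,dx$ on bounded sets. Since $\Phi(\emptyset)=0$, dominated convergence shows that $R^d$ times each side of (9) tends to the corresponding side of (1).

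It remains to check the hypotheses of Proposition 8.

* For Theorem 1, every column of $(A_0\,|\,A_1\,|\,c)$ lies in the column space defining $\operatorname{rk}(P,Q,r)$. So case (a) applies.
* For Theorem 3(1), $p_i=q_i$ implies $a_i=b_i$. So case (b) applies.
* For Theorem 3(2), suppose that three of the closed balls $B(q_l,r_l)$ have no common point. By (13) and compactness, the corresponding caps have no common point for large $R$. So case (c) applies. ∎

## 7. The hyperbolic plane

**Proof of Theorem 2 in $\mathbb H^2$.** Use the hyperboloid model, with
$$
[x,y]=x_0y_0-x_1y_1-x_2y_2=\cosh\operatorname{dist}(x,y)\qquad(x,y\in\mathbb H^2).
$$
Put $\Delta_{ij}=[p_i,p_j]-[q_i,q_j]$. Then $\Delta_{ij}\ge0$ and $\Delta_{ii}=0$.

Define maps $\mathbb H^2\to\mathbb R^N$ by $\mathbf p(x)=([x,p_i])_i$ and $\mathbf q(x)=([x,q_i])_i$. Let $\mu_P$ and $\mu_Q$ be the images of hyperbolic area under these maps. In analogy with (4), define a positive measure $\mathcal K$ on $\mathbb R^N$ by
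$$
\mathcal K(w)=\frac1{4\pi}\int_{\mathbb R}|\tau(1-\tau)|\iint_{\mathbb H^2\times\mathbb H^2}w\big(|1-\tau|\,\mathbf p(x)+|\tau|\,\mathbf q(y)\big)\,dx\,dy\,d\tau.
$$

We compute Laplace transforms at $\xi\in(0,\infty)^N$. The vectors $\sum\xi_ip_i$ and $\sum\xi_iq_i$ are future timelike. Let $a,b>0$ be their Lorentz norms, so that
$$
a^2-b^2=\sum_{i\ne j}\Delta_{ij}\xi_i\xi_j.
$$
Polar coordinates in $\mathbb H^2$ give
$$
\int e^{-\langle\xi,X\rangle}d\mu_P(X)=2\pi\int_0^\infty e^{-a\cosh\rho}\sinh\rho\,d\rho=\frac{2\pi e^{-a}}a,
$$
and likewise for $\mu_Q$ with $b$ in place of $a$. Consequently,
$$
\int e^{-\langle\xi,X\rangle}d\mathcal K(X)=\frac\pi{ab}\int_{\mathbb R}e^{-a|1-\tau|-b|\tau|}\,d\tau<\infty.
$$
Splitting the last integral at $0$ and $1$ gives
$$
(a^2-b^2)\int_{\mathbb R}e^{-a|1-\tau|-b|\tau|}\,d\tau=2\big(ae^{-b}-be^{-a}\big).
$$
So the transform of $\mu_Q-\mu_P$ is $a^2-b^2$ times that of $\mathcal K$. By uniqueness of Laplace transforms,
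$$
\mu_Q-\mu_P=\sum_{i\ne j}\Delta_{ij}\,\partial_i\partial_j\mathcal K\tag{14}
$$
as distributions on $\mathbb R^N$.

By the triangle inequality, $[x,p_i]\le e^{\operatorname{dist}(p_i,p_j)}[x,p_j]$, and likewise for $Q$. Hence all three measures are supported in a cone
$$
\Gamma=\{X:\ 0\le X_i\le CX_j\text{ for all }i,j\}.
$$
With $u_\varepsilon$ from (10), put
$$
v_\varepsilon(X)=u_\varepsilon(\cosh r_1-X_1,\dots,\cosh r_N-X_N).
$$
This function vanishes when $X_i\ge\cosh r_i$ for all $i$. Its support therefore meets $\Gamma$ in a compact set, and we may test (14) against it. By (11), $\partial_i\partial_jv_\varepsilon\ge0$ for $i\ne j$. Thus
$$
\int v_\varepsilon\,d\mu_Q-\int v_\varepsilon\,d\mu_P=\sum_{i\ne j}\Delta_{ij}\,\mathcal K(\partial_i\partial_jv_\varepsilon)\ge0.
$$
Letting $\varepsilon\downarrow0$ gives (1). ∎

**Remark (where the method stops).** Let $A_0,A_1$ be the two coordinate embeddings of $\mathbb R^n$ in $\mathbb R^n\times\mathbb R^n$. The polynomial
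$$
w(x,y)=\big(1-(|x|+|y|)^2\big)\big(1-(|x|-|y|)^2\big)
$$
is nonnegative on $E=\{|x|+|y|\le1\}$. Reading off the moments of order at most four from (5) gives
$$
\frac{K(w)}{K(1)}=\frac{6-2n}{3(n+2)}.
$$
So $K$ is not a positive measure for $n\ge4$. Take $n=4$ and extend a nonnegative test function homogeneously from an affine hyperplane of $\mathbb R^9$. This shows that Proposition 7 fails for $\dim W=9$. Rank nine, the only remaining case in $\mathbb R^3$ and $\mathbb S^3$, therefore needs more than the positivity and homogeneity of $Lu$.

## References

[ABPR] A. Arman, A. Bondarenko, A. Prymak, D. Radchenko, *The Kneser–Poulsen conjecture for $d+5$ balls and uniform contractions*, arXiv:2611.41086.

[BC02] K. Bezdek, R. Connelly, *Pushing disks apart—the Kneser–Poulsen conjecture in the plane*, J. Reine Angew. Math. 553 (2002), 221–236.

[BC04] K. Bezdek, R. Connelly, *The Kneser–Poulsen conjecture for spherical polytopes*, Discrete Comput. Geom. 32 (2004), 101–106.

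[BLN] K. Bezdek, Z. Lángi, M. Naszódi, *Selected topics from the theory of intersections of balls*, Discrete Appl. Math. 382 (2026), 60–82.

[CTZ] H. Cheng, S. P. Tan, Y. Zheng, *On continuous expansions of configurations of points in Euclidean space*, arXiv:1107.0140.

[Cs98] B. Csikós, *On the volume of the union of balls*, Discrete Comput. Geom. 20 (1998), 449–461.

[Cs01] B. Csikós, *On the volume of flowers in space forms*, Geom. Dedicata 86 (2001), 59–79.

[CH] B. Csikós, M. Horváth, *Two Kneser–Poulsen-type inequalities in planes of constant curvature*, arXiv:1711.03352.

[Go14] I. Gorbovickis, *Kneser–Poulsen conjecture for a small number of intersections*, Contrib. Discrete Math. 9 (2014), 1–10.

[Go18] I. Gorbovickis, *The central set and its application to the Kneser–Poulsen conjecture*, Discrete Comput. Geom. 59 (2018); arXiv:1511.08134.

[Hö] L. Hörmander, *Ásgeirsson's mean value theorem and related identities*, J. Funct. Anal. 184 (2001), 377–401.

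[Sl] D. Slepian, *The one-sided barrier problem for Gaussian noise*, Bell System Tech. J. 41 (1962), 463–501.

[WP] P. Wu, Q. Peng, *The Kneser–Poulsen volume inequalities for $d+4$ balls*, arXiv:2612.00056.
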